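\documentclass[a4paper,10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The longest edge of the Euclidean random matching\\
in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the matching that minimizes the sum of the squared distances between
two samples of $n$ uniform points on the flat torus of dimension $d\geq3$. We
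prove that its longest edge is asymptotic, in probability, to
$(\log n/(\gamma_d n))^{1/d}$, and we find the growth exponent of the number of
edges exceeding any given fraction of this length. Here $\gamma_d$ is the best
constant in an inequality for the Monge--Amp\`ere operator on $\R^d$. A
dimensional reduction theorem identifies it with the value of a variational
problem on $\R^{d-2}$. Solving the reduced problem on the line and in the plane
gives $\gamma_3=\pi/3$ and $\gamma_4=\pi^2/8$.
\end{abstract}

\noindent\textbf{A.M.S. subject classification:} 60D05, 49Q22, 60F10, 35J96

\noindent\textbf{Keywords:} random matching, longest edge, optimal transport,
Monge--Amp\`ere equation, dimensional reduction

\tableofcontents

\section{Introduction}

In the Euclidean random matching problem one draws independent uniform points
$X_1,\dots,X_n$ and $Y_1,\dots,Y_n$ on the torus $\mathbb{T}^d=\R^d/\mathbb{Z}^d$
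and looks for the permutation $\varsigma$ that minimizes
\[
\sum_{i=1}^n \operatorname{dist}(X_i,Y_{\varsigma(i)})^2 .
\]
The minimizer is almost surely unique, and the pairs $(X_i,Y_{\varsigma(i)})$ are
called its edges. A typical edge has length of order $\sqrt{\log n/n}$ when
$d=2$~\cite{AKT} and of order $n^{-1/d}$ when $d\geq3$. In the latter case the
rescaled mean cost converges~\cite{GT}.

Much of the recent progress rests on the proposal of~\cite{CLPS} to replace the
Monge--Amp\`ere equation of optimal transport by the Poisson equation. In the
plane this has led to the leading term of the cost~\cite{AST,AGGT} and to the
existence of the next one~\cite{Xu}. For the fluctuations of the cost
see~\cite{FM}.

Less is known about the length $\Lambda_n$ of the longest edge. Let $d\geq3$.
Empty balls force $\Lambda_n^d\geq(1-o(1))\log n/(n|B_1|)$, where $|B_1|$ is the
volume of the unit ball. For the minimal spanning tree the corresponding bound is
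sharp, by a theorem of Penrose~\cite{Pe}. Shor and Yukich~\cite{SY} showed that
\emph{some} matching has all its edges of order at most $(\log n/n)^{1/d}$;
see~\cite{LS,COPW} for the planar minimax problem and~\cite{HPPS} for stationary
matchings with optimal tails. These results do not concern the quadratic
minimizer, which may accept a long edge in order to shorten many others.

For quadratic minimizers, the deterministic estimate of~\cite{BJR} bounds the
largest displacement by a power of the total cost, at the price of a power of
$n$. Much finer local information comes from the large scale regularity theory of
Goldman, Huesmann and Otto~\cite{GHO}, applied to the random displacement
in~\cite{GH}. These estimates hold up to unspecified constants. To our knowledge,
they have not led to the convergence of $n\Lambda_n^d/\log n$ in any dimension
$d\geq3$. The difficulty is that a long edge is produced by a fluctuation of the
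densities of relative size one, to which linearization does not apply.

\medskip

This paper does two things. It proves that the limit exists for every $d\geq3$,
and it expresses the limit through a problem in two fewer dimensions, which we
solve for $d=3$ and $d=4$. We describe the results in the order in which they
are proved.

Section~\ref{sec:reduction} is deterministic. We define $\gamma_d$ as the largest
constant such that
\[
\int_{\R^d}\Big(1-\sqrt{\det(\Id+D^2u)}\Big)^2\dd y\;\geq\;\gamma_d\,\|\nabla u\|_\infty^d
\]
for all $u\in C_c^\infty(\R^d)$ with $\Id+D^2u>0$. We bound the left-hand side
from below by a convex functional of the restriction of $u$ to an arbitrary
affine subspace of codimension two, and we show that nothing is lost in this way
(Theorem~\ref{thm:reduction}).

Section~\ref{sec:matching} treats the matching. Theorem~\ref{thm:main} gives
\begin{equation}\label{eq:intro}
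\frac{n\,\Lambda_n^d}{\log n}\longrightarrow\frac1{\gamma_d}
\qquad\text{in probability, for every }d\geq3 .
\end{equation}
It also shows that, when $\gamma_dt^d<1$, there are $n^{1-\gamma_dt^d+o(1)}$
edges longer than $t(\log n/n)^{1/d}$.

In Section~\ref{sec:explicit} we obtain (Theorem~\ref{thm:explicit})
\[
\gamma_3=\frac{\pi}{3},\qquad \gamma_4=\frac{\pi^2}{8}.
\]
In both cases $\gamma_d=|B_1|/4$. Thus, unlike for the minimal spanning tree, the
longest edge is not determined by the largest empty ball: it exceeds the radius
of that ball by the factor $4^{1/d}$. For $d\geq5$ we have no closed form for the
value of the reduced problem, and we do not treat domains with boundary.

\medskip

Several ideas are taken from earlier work. The passage from the matching to a
semi-discrete problem with Dirichlet masses is due to Xu~\cite{Xu}. Large scales
are controlled by the linearization of~\cite{CLPS,AST,GHO}. Bounding the integral
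of the square root of a Jacobian by a null Lagrangian is the calibration idea
of~\cite{KMW}. Our extension argument uses partial transport~\cite{CM}, with the
boundary acting as a reservoir as in~\cite{FG}. The loss of exactly two
dimensions is familiar from random fields~\cite{PS} and branched
polymers~\cite{BI}, where it is explained by supersymmetry, and we borrow the
name from there. Here it has a direct proof by convex analysis.

\section{Dimensional reduction for convex potentials}\label{sec:reduction}

Put $q(y)=|y|^2/2$. We call $u:\R^d\to\R$ a \emph{potential} if $\varphi=q+u$ is
convex. We write $\varphi^*$ for the Legendre transform, $J=\det D^2\varphi$ for
the determinant of the almost everywhere defined Hessian, and $\mu_u$ for the
image of Lebesgue measure under $\nabla\varphi$. The standard facts (A1)--(A4) on
convex functions that we need are listed in Appendix~\ref{app:convex}.

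Let $\cU_d$ be the set of non-zero $u\in C_c^\infty(\R^d)$ with $\Id+D^2u>0$. For
such $u$ the map $\nabla\varphi$ is a diffeomorphism, and outside $\supp u$ we
have $\nabla\varphi(y)=y$ and $\varphi^*=q$. In particular $\int(J-1)=0$. We set
\[
\cE(u)=\int(1-\sqrt J)^2=2\int(1-\sqrt J),\qquad
\cS(u)=\int(\varphi+\varphi^*-2q),\qquad
\gamma_d=\inf_{u\in\cU_d}\frac{\cE(u)}{\|\nabla u\|_\infty^d}.
\]
For a Radon measure with Lebesgue decomposition $\mu=\mu_a\dd x+\mu_s$ let
\begin{equation}\label{eq:H}
\cH(\mu)=\int(1-\sqrt{\mu_a})^2\dd x+\mu_s(\R^d)
=\sup_{f\in C_c,\ f<1}\Big\{\int f\dd\mu-\int\frac{f}{1-f}\dd x\Big\}.
\end{equation}
The second expression is the usual dual form of a convex functional of
measures~\cite{Ro2}, since $\sup_{f<1}\{af-f/(1-f)\}=(1-\sqrt a)^2$. For
$u\in\cU_d$ a change of variables gives $\cH(\mu_u)=\cE(u)$.

Throughout the paper $d\geq3$ and $k=d-2$. The result of this section is the
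following.

\begin{theorem}\label{thm:reduction}
We have
\[
\gamma_d=2\pi\inf_{v\in\cU_{d-2}}\frac{\cS(v)}{\|\nabla v\|_\infty^d}.
\]
\end{theorem}

Both quotients are invariant under rigid motions and under the rescaling
$u\mapsto\ell^{-2}u(\ell\,\cdot)$. Points of $\R^d=\R^2\times\R^k$ will be
written $(\bar y,s)=(\rho e^{i\theta},s)$.

\subsection{Restriction to codimension two}

\begin{lemma}\label{lem:restriction}
If $u\in\cU_d$ and $v=u(0,\cdot)$, then $\cE(u)\geq2\pi\cS(v)$.
\end{lemma}

\begin{proof}
Let $\psi=q+v$ and $\varphi_\theta(\rho,s)=\varphi(\rho e^{i\theta},s)$ for
$(\rho,s)\in\R^{k+1}$. Choose $K$ with $\supp u\subset B_{K/2}$ and put
$Q=[-K,K]^k$. The determinant of a positive definite matrix is at most the
product of the determinants of two complementary diagonal blocks. Splitting off
the angular direction, we get for $\rho>0$
\[
J\leq\Big(\frac{\partial_\rho\varphi}{\rho}+\frac{\partial_\theta^2\varphi}{\rho^2}\Big)\det D^2\varphi_\theta,
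\qquad\text{hence}\qquad
2\rho\sqrt J\leq\partial_\rho\varphi+\frac{\partial^2_\theta\varphi}{\rho}+\rho\det D^2\varphi_\theta .
\]
We integrate first over $\theta$, which removes the middle term, and then over
$[0,K]\times Q$. For each $\theta$ the first term contributes
$\int_Q(K^2/2+q-\psi)$.

In the last term we use the variables $(\xi,\sigma)=\nabla\varphi_\theta(\rho,s)$.
This change of variables maps $[-K,K]\times Q$ onto itself, and
$\rho=\partial_\xi\varphi_\theta^*$. At the minimum of the convex function
$\varphi_\theta^*(\cdot,\sigma)$ we have $\rho=0$, so the minimal value is
$\psi^*(\sigma)$. Therefore
\[
\int_Q\int_0^K\rho\det D^2\varphi_\theta\dd\rho\dd s
=\int_Q\int_{-K}^K(\partial_\xi\varphi_\theta^*)_+\dd\xi\dd\sigma
=\int_Q\big(K^2/2+q-\psi^*\big).
\]
For the cylinder $Z=\{|\bar y|\leq K\}\times Q$ we have found
$2\int_Z\sqrt J\leq2|Z|-2\pi\cS(v)$, which is the claim.
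\end{proof}

\begin{corollary}\label{cor:lower}
The inequality $\geq$ holds in Theorem~\ref{thm:reduction}, and
$\gamma_d\geq2^{1-d}|B_1|>0$.
\end{corollary}

\begin{proof}
After a rigid motion, $|\nabla u|$ is maximal at $0$ and
$\nabla u(0)\in\{0\}\times\R^k$. Then $\|\nabla v\|_\infty=\|\nabla u\|_\infty$,
and the first claim follows. Rescale so that $e=\nabla v(0)$ is a unit vector.
From $\psi(s)\geq\psi(0)+e\cdot s$, $\psi^*\geq-\psi(0)$ and Young's inequality
we get $\psi+\psi^*-2q\geq(\frac14-|s-\frac e2|^2)_+$. The integral of the
right-hand side over $\R^k$ is $2^{-d}|B_1|/\pi$.
\end{proof}

\subsection{Potentials on the full space}

The potentials that we shall meet do not have compact support. The next
proposition covers them.

\begin{proposition}\label{prop:cutoff}
Let $u$ be a potential such that $\cH(\mu_u)<\infty$ and
\begin{equation}\label{eq:growth}
\int_{B_T}|\nabla u|^2=o(T^2)\qquad\text{as }T\to\infty.
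\end{equation}
Then $\gamma_d\|\nabla u\|_\infty^d\leq\cH(\mu_u)$.
\end{proposition}

\begin{proof}
Write $\mu=\mu_u$, let $A$ be the pointwise Hessian of $u$, and put $j=J^{1/d}$.
By (A2), $\int(1-\sqrt J)^2\leq\cH(\mu)$. The gradients of
$T^{-2}\varphi(T\cdot)$ converge to the identity in $L^2_{\rm loc}$, so (A3)
shows that \eqref{eq:growth} alone implies
\begin{equation}\label{eq:sublinear}
\sup\{|x-y|:\ |y|\leq T,\ x\in\partial\varphi(y)\}=o(T).
\end{equation}
Let $\chi=\chi_1(\cdot/T)$, where $\chi_1\in C_c^\infty(B_2;[0,1])$ equals $1$
on $B_1$. All limits below are for $T\to\infty$.

\emph{Step 1.} The function $\beta=\chi\circ\nabla\varphi-\chi$ vanishes outside
$B_{4T}$ for large $T$, by \eqref{eq:sublinear}. Taylor's formula and
\eqref{eq:growth} give $\|\beta\|_{L^2}\to0$ and
$\int\beta=\int\nabla\chi\cdot\nabla u+o(1)$. By (A2),
\[
\int\chi(1-2\sqrt{\mu_a})\dd x+\int\chi\dd\mu
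=2\int\chi(1-\sqrt J)-\int\beta+2\int\beta(1-\sqrt J).
\]
The left-hand side tends to $\cH(\mu)$ and the last term to zero. Hence
\begin{equation}\label{eq:star}
2\int\chi(1-\sqrt J)-\int\nabla\chi\cdot\nabla u\longrightarrow\cH(\mu).
\end{equation}

\emph{Step 2.} We claim that $\min(|A|,1)\in L^2(\R^d)$. On symmetric matrices
$A\geq-\Id$ consider
\[
F(A)=\big(\tr(\Id+A)-dj\big)+(1-\sqrt J)^2 .
\]
Both summands are non-negative. The function $F$ vanishes only at $0$, has a
non-degenerate minimum there, and tends to infinity with $|A|$. Thus
$F(A)\geq c\min(|A|^2,1)$. Moreover $2(j^{d/2}-1)-d(j-1)\leq C(1-j^{d/2})^2$ for
all $j\geq0$, so that
\[
F(A)\leq2(1-\sqrt J)+\tr A+C(1-\sqrt J)^2 .
\]
By (A1), $\int\chi\tr A\leq-\int\nabla\chi\cdot\nabla u$. Together with
\eqref{eq:star} this bounds $\int\chi F(A)$ uniformly in $T$ and proves the claim.

\emph{Step 3.} Fix $\lambda\in(0,1)$, let $u_T$ be the mean of $u$ on $B_{2T}$,
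and set $\tau=\lambda\chi$ and $\tilde u=\tau(u-u_T)$. Then
$D^2\tilde u=\tau D^2u+E$, where
\[
E=\nabla\tau\otimes\nabla u+\nabla u\otimes\nabla\tau+(u-u_T)D^2\tau,
\qquad\int\tr E=\lambda\int\nabla\chi\cdot\nabla u .
\]
We have $\|E\|_\infty\to0$ by \eqref{eq:sublinear}, and $\|E\|_{L^2}\to0$ by
\eqref{eq:growth} and the Poincar\'e inequality. In particular $q+\tilde u$ is
uniformly convex for large $T$.

Put $M=\Id+\tau A\geq(1-\lambda)\Id$. By Minkowski's determinant inequality,
\[
\sqrt{\det M}\geq g:=(1-\tau+\tau j)^{d/2}\geq1-\tau+\tau\sqrt J-C(1-\tau)(1-\sqrt J)^2,
\]
with $C$ depending only on $d$. For $j\in[\frac12,2]$ the last inequality is
Taylor's formula. For other $j$ it holds because $1-\tau+\tau\sqrt J-g$ vanishes
at $\tau=1$ and has $\tau$-derivative $O(1+\sqrt J)$. Next, for large $T$,
\[
\sqrt{\det(M+E)}\geq g+\tfrac12\tr E-C_\lambda|E|\big(|E|+\min(|A|,1)+|1-\sqrt J|\big).
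\]
Where $|A|\leq1$ this follows by expanding $\sqrt{\det}$ at $M$, where its
gradient is $\frac12\Id+O(|A|)$. Where $|A|>1$ it follows from
$M+E\geq(1-C_\lambda|E|)M$ and $g\leq1+\sqrt J$. The integral of the last term
tends to zero by Step~2. Using \eqref{eq:star} we conclude that
\[
\limsup_{T\to\infty}\ 2\int\big(1-\sqrt{\det(M+E)}\big)\leq\big(\lambda+C(1-\lambda)\big)\cH(\mu).
\]

Finally we mollify $\tilde u$ with a compactly supported kernel. Unless $u$ is
constant, the resulting functions $\tilde u_\varepsilon$ belong to $\cU_d$ for
large $T$ and small $\varepsilon$. By (A1) and Fatou's lemma,
$\limsup_{\varepsilon\to0}\cE(\tilde u_\varepsilon)\leq2\int(1-\sqrt{\det(M+E)})$.
On the other hand
$\liminf_{\varepsilon\to0}\|\nabla\tilde u_\varepsilon\|_\infty\geq\lambda\|\nabla u\|_{L^\infty(B_T)}$.
It remains to let $T\to\infty$ and then $\lambda\to1$.
\end{proof}

\subsection{Extension from codimension two}

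For a rotation invariant $\varphi$, equality in the proof of
Lemma~\ref{lem:restriction} means that
$\det D^2\varphi_\theta=\partial_\rho\varphi/\rho$. In other words,
$\nabla\varphi_\theta$ preserves the measure $\dd\rho\dd s/\rho$ on the
half-space. We therefore construct the extension by optimal transport of this
measure to itself.

\begin{lemma}\label{lem:extension}
For every $v\in\cU_k$ there is a potential $u$ on $\R^d$ that satisfies
\eqref{eq:growth}, $\|\nabla u\|_\infty\geq\|\nabla v\|_\infty$ and
$\cH(\mu_u)\leq2\pi\cS(v)$.
\end{lemma}

\begin{proof}
\emph{Step 1: a partial transport problem.} Let $\psi=q+v$, let $K$ be large, and
put $\delta=K^{-k-2}$ and $Q=[-K,K]^k$. Let $\fm$ be the measure
$\dd\rho\dd s/\rho$ on $[\delta,K]\times Q$. For $y=(\rho,s)$ and $x=(\xi,\sigma)$
define
\[
G(y,x)=x\cdot y-\psi(s)-\psi^*(\sigma)\leq\rho\xi .
\]
Let $\Gamma$ maximize $\int G\dd\Gamma$ among the positive measures whose
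marginals $\Gamma_1,\Gamma_2$ are at most $\fm$. This becomes an ordinary
Kantorovich problem after adding to each side a point with zero gain and with
mass larger than that of $\fm$. The two added points necessarily exchange mass,
so the dual functions can be normalized to vanish there. Duality
\cite[Theorem~5.10]{Vi} then provides functions with
\[
a(y)=\max_x\big(G(y,x)-b(x)\big)_+,\qquad b(x)=\max_y\big(G(y,x)-a(y)\big)_+,
\]
the maxima being over $[\delta,K]\times Q$, such that $a(y)+b(x)=G(y,x)$
$\Gamma$-a.e., $a=0$ $(\fm-\Gamma_1)$-a.e., and $b=0$ $(\fm-\Gamma_2)$-a.e. These
formulas define $a$ and $b$ on the whole half-space, where $a\leq K\rho$ and
$b\leq K\xi$.

The function $\phi=\psi+a$ is convex and non-decreasing in $\rho$, and
$x=\nabla\phi(y)$ for $\Gamma$-a.e.\ $(y,x)$. Almost everywhere on $\{a=0\}$ we
have $\nabla\phi=(0,\nabla\psi)$, which is outside the support of $\fm$. Hence
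$\Gamma_1=1_{\{a>0\}}\fm$, and
$\int\rho\xi\dd\Gamma=\int_Q\int_\delta^K\partial_\rho a\dd\rho\dd s$. The same
holds with $b$ in place of $a$. We add the two identities and use
$a(K,s)+b(K,s)\geq G((K,s),(K,s))$ to get
\begin{equation}\label{eq:mass}
2\int\rho\xi\dd\Gamma\geq K^2|Q|-\cS(v)-2K\delta|Q|=K^2|Q|-\cS(v)-o(1).
\end{equation}

\emph{Step 2: a bound uniform in $K$.} Choose an even $\zeta\in C_c^\infty(\R)$,
equal to $1$ near $0$ and varying so slowly that $\zeta(\rho)v(s)\in\cU_{k+1}$.
Let $\phi_0=q+\zeta v$. Both $\phi_0$ and $\phi_0^*$ are even in the first
variable and have Hessians bounded above and below. Consequently
$a_0=\phi_0-\psi$ and $b_0=\phi_0^*-\psi^*$ are comparable to $\rho^2$ and $\xi^2$
respectively. The plan $\Gamma$ minimizes
\[
\int(a_0+b_0)\dd\fm-\int G\dd\Gamma
=\int\big(\phi_0(y)+\phi_0^*(x)-x\cdot y\big)\dd\Gamma
+\int a_0\dd(\fm-\Gamma_1)+\int b_0\dd(\fm-\Gamma_2).
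\]
For the identity plan restricted to the complement of $\supp(\zeta v)$, this
quantity is bounded uniformly in $K$. The first integrand on the right is at
least $c|x-\nabla\phi_0(y)|^2$. Almost everywhere on $\{a=0\}$ we have
$|\nabla\phi-\nabla\phi_0|^2\leq C\rho^2\leq Ca_0$. It follows that
$\int|\nabla\phi-\nabla\phi_0|^2\dd\fm\leq C$.

The functions $\Phi_K(\bar y,s)=\phi(|\bar y|,s)$ and
$\Phi_0(\bar y,s)=\phi_0(|\bar y|,s)$ are convex on $\R^d$. By (A3), a subsequence
of $\Phi_K-\Phi_K(0)$ converges to a convex function $\Phi=q+u$, and by Fatou's
lemma
\[
\int_{\R^d}\frac{|\nabla\Phi-\nabla\Phi_0|^2}{|\bar y|^2}<\infty .
\]
Since $\Phi_0-q$ has compact support, dominated convergence gives
\eqref{eq:growth}. The weight $|\bar y|^{-2}$ is not integrable near any point
$(0,s)$, and at such a point the continuous field $\nabla(\Phi_0-q)$ equals
$(0,\nabla v(s))$. Hence $\|\nabla u\|_\infty\geq\|\nabla v\|_\infty$.

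\emph{Step 3: the value of $\cH$.} Let $Z=\{\delta\leq|\bar y|\leq K\}\times Q$
and $h=\partial_\rho\phi/\rho$. For measurable $g\geq0$ on $\R^d$, the inequality
$\Gamma_2\leq\fm$ yields
\[
\int_Zh^2\,g(\nabla\Phi_K)=\int_0^{2\pi}\!\!\int\xi^2g(\xi e^{i\theta},\sigma)\dd\Gamma\dd\theta\leq\int_Zg .
\]
Also $\int_Zh=2\pi\int\rho\xi\dd\Gamma$. Let $f\in C_c(\R^d)$ with $f<1$. We
integrate the elementary inequality $f\leq1-2h+h^2/(1-f)$, with $f$ evaluated at
$\nabla\Phi_K$, and apply \eqref{eq:mass}:
\[
\int_Zf(\nabla\Phi_K)-\int_Z\frac f{1-f}\leq2|Z|-4\pi\int\rho\xi\dd\Gamma\leq2\pi\cS(v)+o(1).
\]
By \eqref{eq:sublinear} we can fix $T$ such that $\supp f\subset B_{T/2}$ and all
subgradients of $\Phi$ on $\partial B_T$ have radial component larger than $T/2$.
The same is then true of $\Phi_K$ for large $K$, so $f(\nabla\Phi_K)=0$ outside
$B_T$ by convexity. We may therefore pass to the limit, and \eqref{eq:H} gives
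$\cH(\mu_u)\leq2\pi\cS(v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
One inequality is Corollary~\ref{cor:lower}. The other follows by applying
Proposition~\ref{prop:cutoff} to the potential of Lemma~\ref{lem:extension}.
\end{proof}

\section{The long edges of the matching on $\mathbb{T}^d$}\label{sec:matching}

From now on the torus is dilated so as to have volume $n$, and we put
$r=r_n=(\log n)^{1/d}$. Let $N_n(t)$ be the number of edges of the optimal
matching that are longer than $tr$. We prove the following statement, which
contains \eqref{eq:intro}.

\begin{theorem}\label{thm:main}
Let $d\geq3$ and $t>0$. If $\gamma_dt^d>1$, then $\mathbb{P}(N_n(t)=0)\to1$. If
$\gamma_dt^d<1$, then
\[
\frac{\log N_n(t)}{\log n}\longrightarrow1-\gamma_dt^d\qquad\text{in probability.}
\]
\end{theorem}

We use a representation due to Xu~\cite[Section~2]{Xu}. Its proof is recalled in
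Appendix~\ref{app:dirichlet}.

\begin{proposition}\label{prop:xu}
There is a random periodic potential $u_n$ with the following properties.
\begin{enumerate}
\item[(i)] If $(x,y)$ is a lift of an edge $(X_i,Y_{\varsigma(i)})$ such that
$|x-y|$ is its length, then $x\in\partial(q+u_n)(y)$.
\item[(ii)] The measure $\mu_{u_n}$ is the periodic extension of
$\sum_im_i\delta_{X_i}$, where $(m_i/n)_{i\leq n}$ is uniform on the simplex and
independent of $(X_i)_{i\leq n}$.
\end{enumerate}
\end{proposition}

On a larger probability space we write $m_i=c_n\eta_i$, where the $\eta_i$ are
independent standard exponential variables, independent of the $X_i$, and
$c_n=n/\sum_{i\leq n}\eta_i$. We shall study the rescaled potentials
\[
u_n^{z,\ell}(y)=\ell^{-2}\big(u_n(z+\ell y)-u_n(z)\big).
\]
The image measure of $u_n^{z,r}$ is $c_n\nu^z$, where
$\nu^z=r^{-d}\sum\eta_i\delta_{(X_i-z)/r}$ and the sum runs over all lifts.

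An image measure does not change when a constant is added to $\nabla u$, so we
also need to control $\nabla u$ on large scales. Let $u$ be a potential with
bounded gradient. Taylor's formula for a test function gives
\[
\Delta u=1-\mu_u+\dv\dv\Theta,\qquad
\Theta=\int_{\R^d}\int_0^1(1-\tau)\,\nabla u(y)\otimes\nabla u(y)\,\delta_{y+\tau\nabla u(y)}\dd\tau\dd y .
\]
Let $P_R$ be the Gaussian density with covariance $R^2\Id$. The third derivatives
of its Newtonian potential are bounded by $C\kappa_R$, where
$\kappa_R(y)=(R+|y|)^{-d-1}$. We can thus define
\[
V_R[u]=\nabla u*P_R-\sum_{i,j}\big(\nabla\partial_i\partial_j\Delta^{-1}P_R\big)*\Theta_{ij}.
\]
This is a bounded curl-free field, and
\begin{equation}\label{eq:V}
\dv V_R=(1-\mu_u)*P_R,\qquad
|\nabla u*P_R-V_R|\leq C\kappa_R*|\nabla u|^2\quad\text{if }R\geq\|\nabla u\|_\infty .
\end{equation}
We have $V_R*P_{R'}=V_{\sqrt{R^2+R'^2}}$, so $\|V_R\|_\infty$ is non-increasing in
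$R$. Moreover $V_R[u_n^{z,\ell}]=\ell^{-1}V_{R\ell}[u_n](z+\ell\,\cdot)$. If
potentials with uniformly bounded gradients converge locally uniformly, then
their image measures converge vaguely and their fields $V_R$ converge pointwise,
by (A3) and dominated convergence. The limits that we obtain will satisfy the
following condition.

\begin{description}
\item[Hypothesis Z.] The potential $u$ has bounded gradient, and
$\|V_R[u]\|_\infty\to0$ as $R\to\infty$.
\end{description}

\subsection{Probabilistic estimates}

\begin{lemma}\label{lem:field}
For every $\varepsilon>0$ there is $R$ such that
$\mathbb{P}(\|V_{Rr}[u_n]\|_\infty\leq\varepsilon r)\to1$.
\end{lemma}

\begin{proof}
Put $\ell=Rr$. The field $V_\ell[u_n]$ is periodic. It has mean zero, because
$u_n$ is periodic and the kernel acting on $\Theta$ is odd. By \eqref{eq:V} it
equals $c_n\sum_i\eta_ig(\cdot-X_i)$, where $g$ is periodic, has mean zero, and
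has Fourier coefficients of modulus $n^{-1}|p|^{-1}e^{-\ell^2|p|^2/2}$ at the
non-zero frequencies $p$. Comparing sums with integrals and using $d\geq3$, we
find
\[
\|g\|_\infty\leq C\ell^{1-d},\qquad\|\nabla g\|_\infty\leq C\ell^{-d},\qquad
n\,\mathbb{E}|g(X_1)|^2\leq C\ell^{2-d}.
\]
Bernstein's inequality gives, for each $z$,
\[
\mathbb{P}\Big(\Big|\sum_i\eta_ig(z-X_i)\Big|>\frac{\varepsilon r}{2}\Big)
\leq C\exp\big(-c\min(\varepsilon^2R^{d-2},\varepsilon R^{d-1})\log n\big).
\]
For large $R$ we can take a union bound over a grid of mesh $1/n$. This suffices,
since $c_n\to1$ in probability and $V_\ell[u_n]$ is $Cn$-Lipschitz.
\end{proof}

Fix a set of at most $Cn$ \emph{centres} such that each point of the torus is
within distance $1$ of one of them. Fix also a sequence $(f_j)$ of test functions
that suffices to compute the supremum in \eqref{eq:H} for every $\mu$. For
$\alpha>0$, a centre $z$ is called \emph{$\alpha$-regular} if
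\[
\int f_j\dd\nu^z-\int\frac{f_j}{1-f_j}\dd x\leq\alpha\qquad\text{for all }j\leq j_n .
\]
Here $j_n\to\infty$ so slowly that $j_n=o(\log n)$ and that the sets
$r\supp f_j$, $j\leq j_n$, fit into one period.

\begin{lemma}\label{lem:regular}
With probability tending to one, at most $n^{1-\alpha}\log n$ centres are not
$\alpha$-regular.
\end{lemma}

\begin{proof}
For $f=f_j$ with $j\leq j_n$,
\[
\mathbb{E}\exp\Big(r^d\int f\dd\nu^z\Big)=\Big(1+\frac{r^d}n\int\frac f{1-f}\Big)^n
\leq\exp\Big(r^d\int\frac f{1-f}\Big).
\]
Since $r^d=\log n$, a given centre fails to be $\alpha$-regular with probability
at most $j_nn^{-\alpha}$. Markov's inequality concludes the proof.
\end{proof}

\begin{lemma}\label{lem:occurrence}
Let $u_0\in\cU_d$ with $\cE(u_0)<\alpha<1$, let $\mathcal{N}$ be a vague
neighbourhood of $\mu_0=\mu_{u_0}$, and let $D>0$. With probability tending to
one there are at least $n^{1-\alpha}$ points $z$ of the torus, at mutual
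distances larger than $Dr$, such that $\nu^z\in\mathcal{N}$.
\end{lemma}

\begin{proof}
Choose a cube $\Sigma$ of side larger than $D$, a partition of $\Sigma$ into small
cubes $\Sigma_l$, and $\varepsilon>0$, such that a measure $\nu$ belongs to
$\mathcal{N}$ whenever $|\nu(\Sigma_l)-\mu_0(\Sigma_l)|<\varepsilon$ for all $l$.
The torus contains $cn/\log n$ disjoint cubes $z+r\Sigma$.

Extend $(X_i,\eta_i)$ to an infinite independent sequence, and keep at first only
$n'$ terms, where $n'$ is an independent Poisson variable of mean $n-n^{2/3}$. The
masses of disjoint sets are then independent compound Poisson variables. By
Cram\'er's theorem, each of the cubes satisfies the conditions above with
probability at least $n^{-I-o(1)}$, where
\[
I=\sum_l\big(\sqrt{\mu_0(\Sigma_l)}-\sqrt{|\Sigma_l|}\big)^2\leq\cH(\mu_0)<\alpha
\]
by the Cauchy--Schwarz inequality. With probability tending to one, at least
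$2n^{1-\alpha}$ cubes do so and $0\leq n-n'\leq2n^{2/3}$. The remaining $n-n'$
points hit a given cube with conditional probability $o(1)$. Hence, with
probability tending to one, they miss at least half of these cubes.
\end{proof}

\subsection{Analysis of the limit potentials}

\begin{lemma}\label{lem:energy}
Let $u$ satisfy Hypothesis~Z and $\cH(\mu_u)<\infty$. Then \eqref{eq:growth}
holds. If $\mu_u-1$ has compact support, then $\nabla u\in L^2(\R^d)$.
\end{lemma}

\begin{proof}
By rescaling we assume $|\nabla u|\leq1$. Write $\mu=\mu_u$. Separating the set
$\{\mu_a\leq4\}$ from the rest, we see that $\mu-1$ is the sum of an $L^2$
function and a finite measure, and that $\mu$ is at most $4\dd x$ plus a finite
measure. So $(1-\mu)*P_R\in L^2$, and
$\tilde V=\nabla\Delta^{-1}((1-\mu)*P_R)$ belongs to $L^{2d/(d-2)}$ by the Sobolev
inequality. The tempered field $V_R-\tilde V$ has zero curl and zero divergence,
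so it is harmonic and equals its Gaussian averages. These tend to zero by
Hypothesis~Z. Hence $V_R=\tilde V\in L^{2d/(d-2)}$. If $\mu-1$ has compact support,
then $V_R(y)=O(|y|^{1-d})$ at infinity, and $V_R\in L^2$.

Let $T\geq R\geq1$ and $\omega(y)=(1+|y|/T)^{-d-1}$. Denote by $\|\cdot\|$ the norm
of $L^2(\omega\dd y)$ and put $N=\|\nabla u\|<\infty$. Splitting the integral
$\int\kappa_R(z)\omega(y-z)\dd z$ at $|z|=|y|/2$ shows that
$\kappa_R*\omega\leq C\omega/R$. Since $\int\kappa_R=C/R$, the Cauchy--Schwarz
inequality then gives $\|\kappa_R*g\|\leq C\|g\|/R$. Decompose $u=\bar u+\hat u$
with $\bar u=u*P_R$. Integrating $\nabla u$ along segments gives $|\hat u|\leq CR$
and $\|\hat u\|\leq CRN$.

With $x=y+\nabla u(y)$, the convexity of $q+u$ implies
$u(x)-u(y)\geq\frac12|\nabla u(y)|^2$. Therefore
\[
\frac{N^2}2\leq\int\omega(y)\big(\bar u(x)-\bar u(y)\big)\dd y+\int\omega\hat u\dd(\mu-1)
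+\int\big(\omega(y)-\omega(x)\big)\hat u(x)\dd y .
\]
Below, $C$ depends only on $d$, while $C'$ may also depend on $\cH(\mu)$. By
\eqref{eq:V} and $|\nabla P_R|\leq C\kappa_R$,
\[
|\bar u(x)-\bar u(y)|\leq|\nabla u(y)|\,\big(|V_R|+C\kappa_R*|\nabla u|\big)(y),
\]
so the first integral is at most $N(\|V_R\|+CN/R)$. The second is at most
$C'R(N+1)$, by the decomposition of $\mu-1$. For the third we use
$|\omega(y)-\omega(x)|\leq CT^{-1}\sqrt{\omega(x)\omega(y)}\,|\nabla u(y)|$ and
$\int\omega\hat u^2\dd\mu\leq C'R^2(N^2+1)$, which give the bound
$C'RT^{-1}N(N+1)$.

We fix $R$ large and then take $T$ large. The quadratic terms are absorbed, and we
obtain $N^2\leq C'(1+\|V_R\|^2)$. Now $\|\omega\|_{L^{d/2}}=CT^2$. Applying
H\"older's inequality outside a large fixed ball, we get $\|V_R\|^2=o(T^2)$, which
proves \eqref{eq:growth}. If $V_R\in L^2$, then $N$ remains bounded as
$T\to\infty$.
\end{proof}

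\begin{corollary}\label{cor:limit}
Let $u$ satisfy Hypothesis~Z. Then $\gamma_d\|\nabla u\|_\infty^d\leq\cH(\mu_u)$.
If $\mu_u=\mu_{u_0}$ for some $u_0\in\cU_d$, then $u-u_0$ is constant.
\end{corollary}

\begin{proof}
The first claim follows from Lemma~\ref{lem:energy} and
Proposition~\ref{prop:cutoff}. In the second case $\nabla u\in L^2$, so
$u\in L^{2d/(d-2)}$ after subtracting a constant. Being Lipschitz, $u$ tends to
zero at infinity, and so does
$(q+u)^*(x)-q(x)=\sup_y\{-u(y)-\frac12|x-y|^2\}$. The convex functions $(q+u)^*$
and $(q+u_0)^*$ both have Monge--Amp\`ere measure $\mu_{u_0}$, and their
difference tends to zero at infinity. By (A4) they coincide.
\end{proof}

By Lemma~\ref{lem:field} and a diagonal argument, there are numbers $R_j$,
integers $i_n\to\infty$ and events $\Omega_n$ with $\mathbb{P}(\Omega_n)\to1$ on
which
\begin{equation}\label{eq:Omega}
|c_n-1|\leq n^{-1/3},\qquad\|V_{R_jr}[u_n]\|_\infty\leq r/j\quad\text{for all }j\leq i_n,
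\end{equation}
and on which at most $\log n$ of the points $Y_i$ lie within distance $1$ of any
given centre. The last requirement follows from the binomial tail bound.

\begin{lemma}\label{lem:compact}
Take any configurations in $\Omega_n$ and any points $z_n$, along a sequence
$n\to\infty$. Then the gradients of $u_n^{z_n,r}$ are uniformly bounded, and a
subsequence converges locally uniformly to a potential satisfying Hypothesis~Z.
\end{lemma}

\begin{proof}
Let $\ell_n=\|\nabla u_n\|_\infty$ and suppose that $\ell_n/r\to\infty$ along a
subsequence. Pick $y_n$ with $|\nabla u_n(y_n)|\geq\ell_n/2$. The potentials
$u_n^{y_n,\ell_n}$ are $1$-Lipschitz, and by (A3) any limit $u$ of them has
$\|\nabla u\|_\infty\geq\frac12$. For fixed $R$ and large $n$, \eqref{eq:Omega}
gives $\|V_R[u_n^{y_n,\ell_n}]\|_\infty\leq r/\ell_n$. So $V_R[u]=0$ for all $R$,
and $\mu_u$ is Lebesgue measure by \eqref{eq:V}. Since $\gamma_d>0$, this
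contradicts Corollary~\ref{cor:limit}.

Hence $\ell_n=O(r)$, and $u_n^{z_n,r}$ has a convergent subsequence. By
\eqref{eq:Omega} its limit satisfies $\|V_{R_j}\|_\infty\leq1/j$ for every $j$.
\end{proof}

\subsection{Counting the long edges}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Upper bound.} Let $0<\alpha<\gamma_dt^d$. We claim that for large $n$, on
$\Omega_n$, no edge longer than $tr$ has its $Y$-endpoint within distance $1$ of
an $\alpha$-regular centre. Otherwise we apply Lemma~\ref{lem:compact} to a
sequence of counterexamples and their centres $z_n$, and obtain a limit $u$. The
measures $\nu^{z_n}$ converge vaguely to $\mu_u$, so $\cH(\mu_u)\leq\alpha$ by
regularity and \eqref{eq:H}. By Proposition~\ref{prop:xu}(i) and (A3),
$\partial(q+u)(0)$ contains a vector of norm at least $t$.
Corollary~\ref{cor:limit} now gives $\gamma_dt^d\leq\alpha$, a contradiction.

By the claim and Lemma~\ref{lem:regular}, $N_n(t)\leq n^{1-\alpha}(\log n)^2$ with
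probability tending to one. If $\gamma_dt^d>1$ we take $\alpha>1$ and get
$N_n(t)=0$. Otherwise we let $\alpha$ increase to $\gamma_dt^d$.

\emph{Lower bound.} Let $\gamma_dt^d<\alpha<1$. By the definition of $\gamma_d$
and rescaling, there are $u_0\in\cU_d$ and $y_0\in\R^d$ with $\cE(u_0)<\alpha$ and
$|\nabla u_0(y_0)|>t$. Put $x_0=y_0+\nabla u_0(y_0)$. We claim that $\mu_{u_0}$ has
a neighbourhood $\mathcal{N}$ with the following property: for large $n$, on
$\Omega_n$, if $\nu^z\in\mathcal{N}$, then some edge longer than $tr$ has its
$X$-endpoint within distance $r$ of $z+rx_0$.

If not, there are counterexamples with $n\to\infty$ and $\nu^{z_n}\to\mu_{u_0}$.
By Lemma~\ref{lem:compact} and Corollary~\ref{cor:limit}, a subsequence of
$u_n^{z_n,r}$ converges to $u_0$ up to a constant. Since $\mu_{u_0}$ has a
positive density, $\nu^{z_n}$ has atoms $x_n\to x_0$. Their rescaled partners
$y_n$ are bounded and satisfy $x_n\in\partial(q+u_n^{z_n,r})(y_n)$. As
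$\nabla(q+u_0)$ is injective, (A3) forces $y_n\to y_0$. Then $|x_n-y_n|>t$ for
large $n$, a contradiction.

We apply Lemma~\ref{lem:occurrence} to this $\mathcal{N}$ with $D=2$, so that
different points $z$ give different edges. It follows that
$N_n(t)\geq n^{1-\alpha}$ with probability tending to one. Letting $\alpha$
decrease to $\gamma_dt^d$ completes the proof.
\end{proof}

\section{The constants in dimensions three and four}\label{sec:explicit}

We now solve the reduced problem for $k=1$ and $k=2$.

\begin{theorem}\label{thm:explicit}
We have $\gamma_3=\pi/3$ and $\gamma_4=\pi^2/8$.
\end{theorem}

We parametrize the graph of $\nabla\psi$ by the midpoint of a point and its image,
as in Minty's description of monotone maps (see~\cite{AA}). Norms of matrices are
operator norms.

\begin{lemma}\label{lem:minty}
For $k\in\{1,2\}$,
\[
\gamma_{k+2}=\pi\inf\Big\{\frac{\int|\nabla w|^2}{\|\nabla w\|_\infty^{k+2}}:\
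w\in C_c^\infty(\R^k)\setminus\{0\},\ |D^2w|<2\Big\}.
\]
\end{lemma}

\begin{proof}
For such $w$, the maps $s=z-\frac12\nabla w(z)$ and $\sigma=z+\frac12\nabla w(z)$
are diffeomorphisms. Define $v(s)=w(z)-\frac14|\nabla w(z)|^2$ and $\psi=q+v$. Then
\[
\nabla v(s)=\nabla w(z),\qquad\nabla\psi(s)=\sigma,\qquad
(\psi^*-q)(\sigma)=-w(z)-\tfrac14|\nabla w(z)|^2 .
\]
With $W=D^2w$ we have $D^2\psi=(\Id+W/2)(\Id-W/2)^{-1}>0$, so $v\in\cU_k$. Every
$v\in\cU_k$ arises in this way, with $z=s+\frac12\nabla v(s)$. Changing variables,
\[
\cS(v)=\int\big(w-\tfrac14|\nabla w|^2\big)\det(\Id-W/2)
-\int\big(w+\tfrac14|\nabla w|^2\big)\det(\Id+W/2).
\]
For $k=1$ this equals $\frac12\int|\nabla w|^2$. For $k=2$ there is the additional
term $-\frac18\int|\nabla w|^2\det W$. It vanishes, being the integral of the
pull-back of an exact form under the compactly supported map $\nabla w$. The lemma
now follows from Theorem~\ref{thm:reduction}.
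\end{proof}

\begin{lemma}\label{lem:extremal}
For $k\in\{1,2\}$ there are a bounded set $L\subset\{z_1\geq0\}$ and a bounded
function $w_*$ on $\R^k$, with $2$-Lipschitz gradient and $\nabla w_*(0)=e_1$, such
that
\[
w_*=z_1\mp|z|^2\ \text{ on }\pm L,\qquad-\Delta w_*=2k(1_L-1_{-L}).
\]
The integral $\int|\nabla w_*|^2=4k\int_L(z_1-|z|^2)$ equals $1/3$ for $k=1$ and
$\pi/8$ for $k=2$.
\end{lemma}

\begin{proof}
For $k=1$ take $L=[0,\frac12]$, $w_*(0)=0$ and $w_*'=(1-2|z|)_+$.

For $k=2$ identify $\R^2$ with $\mathbb{C}$, and let $\pm L$ be the two lobes of
the lemniscate $\{|4z^2-1|\leq1\}$. Outside the lobes define
\[
g(z)=\Big(1+\frac1{4z^2-1}\Big)^{1/2},
\]
with the principal branch of the root. There $g$ is holomorphic and
$|g'|=2|4z^2-1|^{-3/2}\leq2$. On the boundary of the lobes
$1/(4z^2-1)=4\bar z^2-1$, so $g=\pm2\bar z$ on $\partial(\pm L)$. Consequently the
vector field
\[
1\mp2z\ \text{ on }\pm L,\qquad1-\overline{g(z)}\ \text{ elsewhere},
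\]
is continuous, $2$-Lipschitz and curl-free. Its divergence is $\mp4$ on $\pm L$ and
zero elsewhere. Let $w_*$ be its primitive with $w_*(0)=0$. At infinity
$\nabla w_*=O(|z|^{-2})$, so $w_*$ is a constant plus $O(|z|^{-1})$, and integration
by parts gives $\int|\nabla w_*|^2=8\int_L(z_1-|z|^2)$. In polar coordinates
$L=\{|z|^2\leq\frac12\cos2\theta,\ |\theta|\leq\frac\pi4\}$, whence
$\int_Lz_1=\pi/32$ and $\int_L|z|^2=\pi/64$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Let $w$ be as in Lemma~\ref{lem:minty}. After a rigid motion and a rescaling,
$\|\nabla w\|_\infty=1$ and $\nabla w(0)=e_1$. Then $|w(z)-w(0)-z_1|\leq|z|^2$, and
\[
\int\nabla w\cdot\nabla w_*=2k\Big(\int_Lw-\int_{-L}w\Big)
\geq4k\int_L(z_1-|z|^2)=\int|\nabla w_*|^2 .
\]
By the Cauchy--Schwarz inequality, $\int|\nabla w|^2\geq\int|\nabla w_*|^2$.

Conversely, subtract from $w_*$ its limit at infinity if $k=2$. Multiply it by
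$\lambda\chi_1(\cdot/T)$, with $\lambda<1$ and $T$ large, and mollify. This gives
admissible functions whose quotients tend to $\int|\nabla w_*|^2$ as the
mollification is removed, $T\to\infty$ and $\lambda\to1$. Hence
$\gamma_{k+2}=\pi\int|\nabla w_*|^2$.
\end{proof}

\appendix

\section{Convex functions}\label{app:convex}

We collect the classical facts used above. Here $\varphi=q+u$ is convex on $\R^d$.

\begin{description}
\item[(A1)] The distributional Hessian of $\varphi$ is a non-negative
matrix-valued measure. Its absolutely continuous part is the pointwise Hessian,
which exists almost everywhere~\cite{AA}. The Hessians of the mollifications of
$\varphi$ converge to the pointwise Hessian almost everywhere.

\item[(A2)] The map $\nabla\varphi$ is injective on $\{J>0\}$. By the area
formula~\cite[Section~5.5]{AGS}, it sends Lebesgue measure on $\{J>0\}$ to a
measure with density $1/J\circ(\nabla\varphi)^{-1}$, and Lebesgue measure on
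$\{J=0\}$ to a singular measure. Hence, if $\mu=\mu_u$ is locally finite and
$g\geq0$,
\[
\int g(\nabla\varphi)\sqrt J\dd y=\int g\sqrt{\mu_a}\dd x,\qquad
\int(1-\sqrt J)^2\dd y\leq\cH(\mu).
\]

\item[(A3)] Suppose that convex functions $\varphi_n$ converge locally uniformly
to $\varphi$. Then their subgradients are locally uniformly bounded, and
$\nabla\varphi_n\to\nabla\varphi$ almost everywhere. If
$x_n\in\partial\varphi_n(y_n)$ and $(x_n,y_n)\to(x,y)$, then
$x\in\partial\varphi(y)$; this in turn implies $|x-y|\leq\|\nabla u\|_\infty$
\cite[Sections~24--25]{Ro}. A sequence $\varphi_n-\varphi_n(0)$ has a convergent
subsequence as soon as, on each ball, $\nabla\varphi_n$ is bounded in $L^2$ outside
sets of measure tending to zero. Indeed, if $x\in\partial\varphi_n(y)$, then
$|\nabla\varphi_n|\geq|x|/2$ on a cone of fixed aperture with vertex $y$.

\item[(A4)] If two convex functions have the same Monge--Amp\`ere measure, the
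maximum of the absolute value of their difference over a closed ball is attained
on its boundary~\cite[Chapter~2]{Fi}. When $\nabla u$ is bounded, the
Monge--Amp\`ere measure of $\varphi^*$ is $\mu_u$.
\end{description}

\section{The Dirichlet law of the cells}\label{app:dirichlet}

The argument below follows the moment computation of~\cite{Xu}.

\begin{proof}[Proof of Proposition~\ref{prop:xu}]
Let $n\geq2$, condition on the targets $X_j$, and put
$C_j(y)=\frac12\operatorname{dist}(y,X_j)^2$. Take non-negative integers
$l_1,\dots,l_n$ with sum $l$, and $n-1+l$ independent uniform sources. Consider the
transport problem in which every source has mass $1$ and $X_j$ has mass
$l_j+1-1/n$. The differences $C_i-C_j$ have atomless laws, so almost surely no
cycle has zero alternating cost. The optimal plan is therefore unique, and its
support is a forest. The targets in one component have integer total mass, so the
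forest is a spanning tree.

Counting its edges, the sum of $\deg-1$ over the sources is $n-1$. At most $l_j$
sources of degree one are attached to $X_j$, so at least $n-1$ sources have degree
two or more. It follows that exactly $n-1$ sources have degree two, and that
exactly $l_j$ sources of degree one are attached to $X_j$.

Call any set of $n-1$ sources a base. The problem with $l=0$ associates with a base
dual prices $p_j$, unique up to a common constant, and cells
$\{y:p_j-C_j(y)=\max_i(p_i-C_i(y))\}$. Each source of the base lies in the cells of
its two neighbours in the tree. For the base $Y_1,\dots,Y_{n-1}$ define
$u_n=\max_j(p_j-C_j)$. Then $q+u_n$ is a supremum of affine functions, and $m_j$ is
the volume of the $j$-th cell. If $Y_n$ lies in the cell of $X_j$, match it to
$X_j$, root the tree at $X_j$, and match each other source to its child. Every
source lies in the cell of its partner, so this matching is optimal. This proves
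(i).

Return to $n-1+l$ sources. Suppose that a base has $l_j$ of the other sources in
its $j$-th cell, for every $j$. Sending these sources to their cells extends the
plan of the base to a plan that is optimal by duality. So the base consists of the
sources of degree two of the optimal plan. Conversely, those sources form a base
with the prescribed counts. Thus exactly one of the $\binom{n-1+l}{l}$ bases has
counts $(l_j)$, and by exchangeability
\[
\frac{l!}{\prod_jl_j!}\;\mathbb{E}\Big[\prod_j(m_j/n)^{l_j}\,\Big|\,X\Big]=\binom{n-1+l}{l}^{-1}.
\]
These are the moments of the uniform law on the simplex, which proves (ii).
\end{proof}

\end{document}
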